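\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Return to equilibrium for the Hartree-Fock-Bogoliubov equations in the Bose-Einstein condensed phase}
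\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the full time-dependent Hartree-Fock-Bogoliubov (HFB) equations for an infinitely extended Bose gas in three dimensions. At every positive temperature below the critical temperature of the ideal gas, and for weak coupling, we construct a Gibbs state that breaks the $U(1)$ symmetry, and we prove that it is nonlinearly asymptotically stable. After a small localized perturbation the condensate returns to its equilibrium value, the excess is carried away by free quasiparticles, and all correlation functions converge. No spectral or stability hypothesis is made. We also show that, although the quasiparticles have an energy gap, the collective mode of the equations is a gapless sound wave, and that this wave is Landau damped at every wave number.
\end{abstract}

\section{Introduction}

This paper determines the long-time behaviour of a condensed Bose gas near thermal equilibrium, within the quasifree dynamics of Bach, Breteaux, Chen, Fr\"ohlich and Sigal \cite{BBCFS}.

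\subsection{The HFB Equations at Positive Density}

A quasifree state of a Bose gas in $\R^3$ is described by a condensate wave function $\phi$ and by truncated two-point functions $\gamma=\gamma^*$ and $\sigma=\sigma^T$. Put
\[
\Gamma=\begin{pmatrix}\gamma&\sigma\\ \bar\sigma&1+\bar\gamma\end{pmatrix},\quad
\Gamma_{\rm vac}=\begin{pmatrix}0&0\\0&1\end{pmatrix},\quad
S=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\vec\phi=\begin{pmatrix}\phi\\ \bar\phi\end{pmatrix}.
\]
We identify operators with their kernels and write
\[
(v\sharp K)(x,y)=v(x-y)K(x,y),\quad d(\gamma)(x)=\gamma(x,x),\quad j(\gamma)=-i(\nabla_x-\nabla_y)\gamma\big|_{y=x}.
\]
On a $2\times2$ matrix of kernels, $d$ and $j$ act on the upper left entry. The density is $\varrho=|\phi|^2+d(\gamma)$ and the current is $J=2\im(\bar\phi\nabla\phi)+j(\gamma)$. For a pair potential $v$, and in a frame rotating with the chemical potential $\mu$, the HFB equations of \cite{BBCFS} read
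\begin{align}
i\p_t\phi&=(-\Delta-\mu+v*\varrho)\phi+(v\sharp\gamma)\phi+(v\sharp\sigma)\bar\phi,\label{hfb1}\\
i\p_t\Gamma&=S\Lambda\Gamma-\Gamma\Lambda S,\qquad
\Lambda=-\Delta-\mu+v*\varrho+v\sharp\big(\Gamma-\Gamma_{\rm vac}+|\vec\phi\rangle\langle\vec\phi|\big).\label{hfb2}
\end{align}
The interaction terms in $\p_t|\phi|^2$ and in $\p_td(\gamma)$ cancel each other, so that
\begin{equation}\label{cont}
\p_t\varrho+\operatorname{div}J=0.
\end{equation}

We use $\hat f(p)=\int e^{-ipx}f(x)\,dx$, and every integral over momenta includes the factor $(2\pi)^{-3}$. Our standing assumptions are the following.
\begin{itemize}
\item[(a)] $v=\la w$, where $w$ is a real radial Schwartz function with $\hat w(0)>0$.
\item[(b)] The inverse temperature $\beta\in(0,\infty)$ and the density $\rho$ satisfy
\[
\rho>\rho_c:=\int(e^{\beta p^2}-1)^{-1}dp .
\]
\item[(c)] $0<\la\le\la_0$, where $\la_0=\la_0(w,\beta,\rho)$ is sufficiently small.
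\end{itemize}

\subsection{Symmetry-Breaking Gibbs States}

Let $\phi_\beta=\sqrt{\rho_0}$ be constant, and let $\gamma_\beta,\sigma_\beta$ be real radial Fourier multipliers with $\rho_0+\int\gamma_\beta\,dp=\rho$. Put $g_\gamma=\hat w*\gamma_\beta$ and $g_\sigma=\hat w*\sigma_\beta$. The right side of \eqref{hfb1} vanishes for $\mu=\la(\rho\hat w(0)+g_\gamma(0)+g_\sigma(0))$. With this $\mu$, the operator $\Lambda$ is the multiplier $\Lambda_\beta=\big(\begin{smallmatrix}A&B\\B&A\end{smallmatrix}\big)$, where $F_\pm=A\pm B$ are given by
\begin{equation}\label{F}
\begin{split}
F_+&=p^2+\la\big(2\rho_0\hat w+g_\gamma-g_\gamma(0)+g_\sigma-g_\sigma(0)\big),\\
F_-&=p^2+\la\big(g_\gamma-g_\gamma(0)-g_\sigma-g_\sigma(0)\big).
\end{split}
\end{equation}
If $F_\pm>0$, we define
\[
E=\sqrt{F_+F_-},\quad \alpha=\tfrac14\log\frac{F_-}{F_+},\quad
\cU=\begin{pmatrix}\cosh\alpha&\sinh\alpha\\ \sinh\alpha&\cosh\alpha\end{pmatrix},\quad
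n=\frac1{e^{\beta E}-1},
\]
and $N=\diag(n,1+n)$. Then $\cU S\cU=S$ and $\cU\Lambda_\beta\cU=E$. The state is an \emph{HFB Gibbs state} if it is the thermal state of its own quadratic Hamiltonian, that is, if $\Gamma_\beta=\cU N\cU$. Explicitly,
\begin{equation}\label{gibbs}
\gamma_\beta=n+(1+2n)\sinh^2\alpha,\qquad \sigma_\beta=-(1+2n)\frac B{2E}.
\end{equation}
Such a state is a static solution of \eqref{hfb1}--\eqref{hfb2}.

\subsection{Summary of Main Results}

Under assumptions (a)--(c) we prove the following.
\begin{itemize}
\item \emph{Existence} (Theorem \ref{thm:gibbs}). There is an HFB Gibbs state with $\phi_\beta\ne0$ and $\sigma_\beta\neq0$. Its quasiparticle energy $E$ has a gap of order $\la^{5/4}$.
\item \emph{Sound and Landau damping} (Theorem \ref{thm:sound}). The dispersion function of the linearized equations equals $z^2-\Omega(q)^2$ up to a small error, where $\Omega$ is Bogoliubov's gapless dispersion law to leading order. This holds uniformly down to zero frequency. The dispersion function has no zeros in the closed upper half-plane.
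\item \emph{Return to equilibrium} (Theorem \ref{thm:main}, the main result). Every perturbation of the Gibbs state that is small in $\jb x^{-1}H^6$ gives a global solution. This solution scatters, and as $t\to\infty$,
\[
\sup_x|\phi(t,x)-\phi_\beta|+\sup_{x,y}|(\Gamma(t)-\Gamma_\beta)(x,y)|\longrightarrow0 .
\]
\end{itemize}
The perturbation need not have any symmetry, and it may add particles and energy. Its admissible size depends on $\la$. The results concern the HFB equations, not the many-body dynamics. They do not cover zero temperature, where Landau damping is absent.

In \cite{BBCFS} the equations are shown to be well posed for finitely many particles, gauge-invariant Gibbs states are constructed, and the existence of symmetry-breaking ones is suggested. Condensed minimizers of the translation-invariant free energy were obtained by Napi\'orkowski, Reuvers and Solovej \cite{NRS}. Sigal \cite{Sigal} lists the equilibrium states, their excitation spectrum and the dynamics near them as key problems for the HFB system. For the relation of the equations to many-body dynamics, see \cite{GM,CDS}.

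The gap in $E$ conflicts with Goldstone's theorem and is a classical objection to HFB theory \cite{HM,Griffin}. Hohenberg and Martin \cite{HM} argued that the \emph{response} of a conserving approximation is nevertheless gapless. Landau damping of this response was computed perturbatively in \cite{SK,Giorgini}; see \cite{DP} for a mathematical study of the lowest-order rates. Theorem \ref{thm:sound} confirms this picture for the complete linearized HFB system.

Asymptotic stability at positive density was first proved by Lewin and Sabin \cite{LS} for the Hartree equation; see also \cite{CHP,CdS,BHS}. A small exchange term was included by Collot, Danesi, de Suzzoni and Mal\'ez\'e \cite{CDSM} in dimensions $d\ge4$, and by Nguyen and You \cite{NY} for $d\ge3$. These are the closest results. Their equilibria have no condensate and no pairing, and they satisfy a uniform Penrose condition. For a condensate without thermal cloud, scattering for the Gross-Pitaevskii equation is due to Gustafson, Nakanishi and Tsai \cite{GNT}. We know of no earlier asymptotic stability theorem for the bosonic HFB system at positive density.

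\subsection{Method}

From \cite{LS} we take the general plan: control the mean field in $L^2_{t,x}$ and invert the linear response. The condensate causes three additional difficulties.

First, only the derivatives of its phase are square integrable in space-time, while the pairing field contains the phase itself. We remove this term by a Bogoliubov transformation that follows the local phase.

Second, the linear problem is not a small perturbation of a damped one. The dispersion function vanishes at the origin, the susceptibility diverges as $\la\to0$, and the interaction is the only source of damping. We combine an infrared bound with the continuity equation and with a dissipation identity.

Third, fast condensate particles are damped only at a rate $1/|q|$, which costs half a derivative. We recover it with local smoothing and maximal function estimates, in the manner of \cite{KPV,IK}.

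\subsection{Organization of the paper}

The Gibbs states are constructed in Section \ref{sec:gibbs}. Section \ref{sec:frame} introduces the change of variables and the linearized system. Section \ref{sec:sound} analyzes the dispersion function, and Section \ref{sec:return} proves the main theorem. The infrared bound and the dispersive estimates are proved in Appendices \ref{app:resp} and \ref{app:disp}.

\section{Condensed Gibbs states}\label{sec:gibbs}

In Sections \ref{sec:gibbs}--\ref{sec:sound} and Appendix \ref{app:resp}, implicit constants do not depend on $\la$, unless we write $\ls_\la$ or $\gs_\la$. For a momentum transfer $q$ we put $p'=p+q$. A prime on a function of momentum means evaluation at $p'$. We abbreviate $c=\cosh\alpha$ and $e=E-p^2$.

\begin{theorem}\label{thm:gibbs}
There is an HFB Gibbs state of density $\rho$ for which $\gamma_\beta$ and $\sigma_\beta$ are Schwartz functions and, as $\la\to0$,
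\[
\rho_0\to\rho-\rho_c,\qquad -g_\sigma(0)\asymp\la^{1/2},\qquad \min E=E(0)\asymp\la^{5/4}.
\]
\end{theorem}

\begin{proof}
Let $[g]=\max_{|\nu|\le4}\sup\jb p^6|\p^\nu g|$. Consider the convex set of triples $(\rho_0,g_\gamma,g_\sigma)$, with $g_\gamma,g_\sigma$ real, radial and $C^4$, such that
\[
\tfrac12\le\frac{\rho_0}{\rho-\rho_c}\le2,\qquad [g_\gamma]\le K,\qquad [g_\sigma]\le\la^{1/4},\qquad g_\sigma(0)\le-\la^{1/2}/K .
\]
Define $\gamma_\beta,\sigma_\beta$ by \eqref{F} and \eqref{gibbs}, and map the triple to $(\rho-\int\gamma_\beta,\hat w*\gamma_\beta,\hat w*\sigma_\beta)$.

As functions of $y=p^2$, the symbols $F_\pm$ satisfy
\begin{equation}\label{Fy}
\p_yF_\pm=1+O(\la),\qquad \p_y^2F_\pm=O(\la\jb y^{-1}),
\end{equation}
with $F_+(0)=2\la\rho_0\hat w(0)$ and $F_-(0)=-2\la g_\sigma(0)>0$. For small $\la$ it follows, with constants independent of $K$, that $E\ge p^2/2$, that $E^2\gs p^2(p^2+\la)$, and that
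\[
0\le\gamma_\beta-n\le|\sigma_\beta|\ls\la\jb p^{-6}(E^{-1}+E^{-2}).
\]
Hence $\int|\sigma_\beta|+[\hat w*\sigma_\beta]\ls\la^{1/2}$ and $[\hat w*\gamma_\beta]\ls1$. By dominated convergence, $\int\gamma_\beta\to\rho_c$ uniformly on our set.

In a fixed small ball around $p=0$ we have $\hat w\gs1$, $B\gs\la$ and $-\sigma_\beta\ge B/(\beta E^2)$. This ball contributes at least a constant times $\la^{1/2}$ to $-\int\hat w\sigma_\beta$, and its complement contributes $O(\la)$. Thus the set is mapped into itself if $K$ is large and then $\la$ is small. The map is continuous and has relatively compact range in $\R\times C^4_{\rm loc}\times C^4_{\rm loc}$. The Schauder-Tychonoff theorem gives a fixed point.

At the fixed point $g_\gamma$ and $g_\sigma$ are smooth, and each use of \eqref{gibbs} improves their decay by a factor $\jb p^{-2}$. So they are Schwartz functions, uniformly in $\la$. The remaining claims follow from the bounds above.
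\end{proof}

From now on we fix any state obtained in this way.

\begin{lemma}\label{lem:sym}
Let $e_\infty=-\la(g_\gamma(0)+g_\sigma(0))$.
\begin{enumerate}
\item[(i)] $E$ increases with $|p|$, $c^2\asymp A/E\asymp\p_yE$, and
\begin{align*}
F_+&=p^2+2\la\rho_0\hat w+O(\la\min(p^2,1))\asymp p^2+\la,\\
F_-&=p^2+O(\la^{3/2}+\la\min(p^2,1))\asymp p^2+\la^{3/2}.
\end{align*}
\item[(ii)] The functions $\alpha$, $e-e_\infty$ and $n$ are Schwartz, and each of their seminorms is $O(\la^{-C})$ for some $C$. Outside a fixed ball around the origin, the seminorms are $O(\la)$, $O(\la)$ and $O(1)$, respectively. Moreover $|\nabla e|\ls\la^{1/2}$, and $|\alpha|\ls\la/p^2$ for $|p|\ge\la^{1/2}$.
\item[(iii)] $\operatorname{Hess}E\gs\la^{1/2}$.
\item[(iv)] $\rho-\rho_0=\int n\,dp+O(\la^{1/2})$. For $|q|\le\la^{1/2}$,
\begin{equation}\label{ccn}
\int\jb p^6cc'|n-n'|\,dp\ls|q|\log(1/\la).
\end{equation}
\end{enumerate}
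\end{lemma}

\begin{proof}
Let $H=F_+F_-$. By \eqref{Fy}, $H_y=2A(1+O(\la))$ and $H_{yy}=2+O(\la)$. Also $2c^2=1+A/E$. Together with \eqref{F} this gives (i) and the bounds on seminorms and on $\alpha$ in (ii). We have $\nabla E=2p(A/E)(1+O(\la))$. Here $|p|A/E\ls\la^{1/2}$ for $|p|\le\la^{1/2}$, and $A/E-1\ls\alpha^2\ls\la^2/|p|^4$ otherwise. This bounds $\nabla e$ for $|p|\le1$, which completes (ii).

The tangential eigenvalue of $\operatorname{Hess}E$ is $H_y/E\gs1$. The radial eigenvalue is
\[
E^{-3}\big(H_y(H-yH_y)+2yHH_{yy}\big).
\]
We have $H-yH_y=H(0)-y^2(1+O(\la))$ and $2H\ge(1-O(\la))yH_y$. So the radial eigenvalue is $\gs(\la^{5/2}+y^2)/(y+\la)^2\gs\la^{1/2}$.

The first claim in (iv) follows from $0\le\gamma_\beta-n\le|\sigma_\beta|$. For the second, note that $c^2n\ls1/F_-$, that $n$ decreases with $|p|$, and that $c$ is comparable to a decreasing function. For $|p|\le2|q|$ the integrand is therefore $\ls|p|^{-2}+|p'|^{-2}$. For $|p|\ge2|q|$ we use $|\nabla E|\ls E/|p|$ to bound it by a constant times $|q|\jb p^{-4}/(|p|F_-)$. Integration gives \eqref{ccn}.
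\end{proof}

\section{The HFB equations in a moving quasiparticle frame}\label{sec:frame}

\paragraph{Definition of spaces.}
Throughout, $s=6$, $D=-i\nabla$ and $M=\jb D$. For a kernel $K$, we write $\|K\|_{H^s}$ for its norm in $H^s(\R^6)$, and $K(p',p)$ for its kernel in momentum space. For fixed $q$, the function $p\mapsto K(p+q,p)$ is the \emph{fiber} of $K$ at $q$. Multiplication by $f$ has the constant fiber $\hat f(q)$. With the Fourier multiplier
\[
m=\frac{\jb{p'}}{\jb p}+\frac{\jb p}{\jb{p'}}\ls\min\big(\jb q,\jb{p+p'},\jb p\jb{p'}\big)
\]
we define
\[
\|K\|_\pm=\big\|\jb{x-y}^{\pm4}\,m^{\mp1/2}\,\jb{(p',p)}^sK\big\|_{L^2(\R^6)} .
\]
Mean fields will be measured in $\|\cdot\|_+$, and perturbations of the state in $\|\cdot\|_-$. The corresponding fiber norms are
\[
|K|_\pm=\big\|\jb q^{-s}m^{\mp1/2}\jb{(p',p)}^sK\big\|_{H^{\pm4}(dp)},\qquad \|K\|_\pm^2=\int\jb q^{2s}|K|_\pm^2\,dq .
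\]
A \emph{potential} is a sum $V=V_0+K$ of a scalar multiplication operator and a $2\times2$ matrix of kernels. We put $|V|_+=\jb q|\hat V_0(q)|+|K|_+$ and $\|V\|_+=\|V_0\|_{H^{s+1}}+\|K\|_+$.

All derivatives of these weights are bounded by multiples of the weights themselves. By the Calder\'on-Vaillancourt theorem, the order of the weights is therefore immaterial. For the same reason, multiplication by a bounded function with bounded derivatives, in position space or in momentum space, is bounded in $\|\cdot\|_\pm$. Let $\sum_{k\in\mathbb Z^3}\chi_k(p)^2=1$, where the $\chi_k$ are translates of one smooth function and are supported in the unit balls $\mathcal B_k$ centred at $k$. Then $|K|_\pm^2\asymp\sum_k|\chi_kK|_\pm^2$.

Matrix entries are indexed by $a,b\in\{+,-\}$. We write $u_+=u$ and $u_-=\bar u$. The linearized mean fields are
\begin{align*}
\Lambda_1[u,Q]&=v*\big(\rho_0(u_++u_-)+d(Q)\big)+v\sharp\Big(Q+\rho_0\big(u_a(x)+u_{-b}(y)\big)_{ab}\Big),\\
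Y_a[Q]&=v*d(Q)+\sum_b\int v(x-y)Q_{ab}(x,y)\,dy .
\end{align*}
The fiber of $v(x-y)u(x)$ is $\hat u(q)\hat v(p)$. The Fourier transform of $\int v(x-y)Q(x,y)\,dy$ is $\int\hat v(p)Q(p',p)\,dp$. Since $m^{-1/2}\ls\jb p\jb q^{-1/2}$, we obtain in each fiber
\begin{equation}\label{basic}
|\Lambda_1[u,Q]|_+\ls\la\jb q^{-1/2}(|u_+|+|u_-|)+\la|Q|_-,\qquad |Y_a[Q]|\ls\la\jb q^{-1/2}|Q|_- .
\end{equation}
Also $\|d(Q)\|_{L^2}+\|j(Q)\|_{L^2}\ls\|Q\|_-$, and the same holds with $\|Q\|_{H^s}$ on the right.

\paragraph{Change of variables.}
For a real function $\theta$ and an operator $K$, let $K^\theta=e^{i\theta S}Ke^{-i\theta S}$. Let $\chi=1_{|D|\le1}$. We describe a solution of the HFB equations by the unknowns $(u,\theta,Z)$ defined through
\begin{equation}\label{ansatz}
\phi=\sqrt{\rho_0}\,(e^{i\theta}+u),\quad \Gamma=\cU^\theta(N+Z)\,\cU^\theta,\quad \p_t\theta=\chi\im u,\quad\theta(0)=0 .
\end{equation}
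Thus $\theta$ solves $\p_t\theta=\chi(\im\phi/\sqrt{\rho_0}-\sin\theta)$, a globally Lipschitz equation in $L^2$. The perturbations with the phase removed are
\begin{equation}\label{Qg}
u^g=e^{-i\theta}u,\qquad Q^g=\Gamma^{-\theta}-\Gamma_\beta=\cU\,(Z^{-\theta}+N^{-\theta}-N)\,\cU .
\end{equation}
The interaction terms are covariant under local changes of phase. Hence $\Lambda=p^2+(\Lambda_\beta-p^2+\Lambda^g)^\theta$, with
\[
\Lambda^g=\Lambda_1[u^g,Q^g]+\rho_0\,v*|u^g|^2+\rho_0\,v\sharp|\vec u^{\,g}\rangle\langle\vec u^{\,g}| .
\]
Moreover $(i\p_t-Sp^2)^{-\theta}=i\p_t-Sp^2-SX$, where
\[
X=X_1+|\nabla\theta|^2,\qquad X_1=\p_t\theta+S(\nabla\theta\cdot D+D\cdot\nabla\theta).
\]
Conjugate $i\p_t-S\Lambda$ successively by $e^{i\theta S}$, by $\cU$ and by $e^{-i\theta S}$, using $\cU^{-1}=S\cU S$. The result is $i\p_t-S(E+V)$, where
\begin{equation}\label{V}
V=\big(\cU(\Lambda^g+X)\cU-X\big)^\theta+\big(e(D)^\theta-e(D)\big).
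\end{equation}
Since $\cU-1$ is smoothing, $V$ contains no differential operator. It also vanishes if $u=0$, $Z=0$ and $\theta$ is constant. These two properties are the purpose of \eqref{ansatz}. With $\cE Z=SEZ-ZSE$, the HFB equations become
\begin{align}
i\p_tZ&=\cE Z+SV(N+Z)-(N+Z)VS,\label{Zeq}\\
i\p_tu&=-\Delta u+e^{i\theta}\Big((A-p^2)u^g+B\bar u^g+Y_+[Q^g]+\p_t\theta-i\Delta\theta+|\nabla\theta|^2+\mathcal N\Big),\label{ueq}
\end{align}
where
\[
\mathcal N=\rho_0\,v*|u^g|^2+(v*(\varrho-\rho))u^g+(v\sharp Q^g_{++})u^g+(v\sharp Q^g_{+-})\bar u^g .
\]

\paragraph{The linearized system.}
The linear parts of $Q^g$, $V$, $\varrho-\rho$ and $J$ are
\begin{align*}
Q&=\cU(Z-i[\theta S,N])\cU,& V_1&=\cU(\Lambda_1[u,Q]+X_1)\cU-X_1+i[\theta S,e(D)],\\
\varrho_1&=2\rho_0\re u+d(Q),& J_1&=2\rho\nabla\theta+2\rho_0\nabla\im u+j(Q).
\end{align*}
Let $\cI F=-i\int_0^te^{-i(t-t')\cE}F(t')\,dt'$. The linearized system with inhomogeneities $f$ and $Z^\flat$ is
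\begin{align}
i\p_tu&=Au+B\bar u+\p_t\theta-i\Delta\theta+Y_+[Q]+f,\label{L1}\\
Z&=\cI(SV_1N-NV_1S)+Z^\flat .\label{L2}
\end{align}
If $Z^\flat=0$, linearizing the computation behind \eqref{cont} gives
\begin{equation}\label{lincont}
\p_t\varrho_1+\operatorname{div}J_1=2\rho_0\im f .
\end{equation}

We take the Fourier transform in $x$ and the Laplace transform $\int_0^\infty e^{izt}(\cdot)\,dt$ in time, and keep the same letters. Then $u_+$ and $u_-$ are independent numbers, and the kernels retain only the linear symmetry $Q_{ab}(x,y)=Q_{-b,-a}(y,x)$. Define $2\times2$ matrices by
\[
\Phi_{ab}=aE'-bE,\qquad \kappa_{\pm\pm}=\pm(n-n'),\qquad\kappa_{\pm\mp}=\pm(1+n+n').
\]
Note that $\kappa_{ab}$ has the sign of $\Phi_{ab}$. We write $\Phi^d,\kappa^d$ for the diagonal parts and $\circ$ for the entrywise product. Division by $z-\Phi$ is entrywise too. In the fiber $(z,q)$, equation \eqref{L2} reads
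\begin{equation}\label{fiber}
Z=\frac{\kappa\circ V_1}{z-\Phi}+Z^\flat,\qquad V_1=\cU'\Lambda_1\cU-i\theta R,\qquad Q=\cU'(Z-i\theta\kappa^d)\cU,
\end{equation}
where
\begin{equation}\label{R}
R=\cU'\big(z-S(p'^2-p^2)\big)\cU-(z-\Phi^d).
\end{equation}

Only $u+i\theta$ and $Q+i[\theta S,\Gamma_\beta]$ enter the linearization of $(\phi,\Gamma)$. Accordingly, the fiber equations and the quantities $\varrho_1,J_1$ are invariant under the \emph{gauge transformations} $\theta\to\theta+\tau$, $u_\pm\to u_\pm\mp i\tau$, $Q\to Q-i[\tau S,\Gamma_\beta]$. Under them $\Lambda_1$ changes by $-i[\tau S,\Lambda_\beta-p^2]$. The identities $\cU S\cU=S$ and $\cU\Lambda_\beta\cU=E$ then give
\begin{equation}\label{gauge}
Z\to Z-i\tau\,\kappa\circ(\cU'\cU-1),\qquad V_1\to V_1-i\tau\,(z-\Phi)\circ(\cU'\cU-1).
\end{equation}
The invariant amplitude and phase are
\[
r=\tfrac12(u_++u_-),\qquad\vartheta=\theta+\tfrac1{2i}(u_+-u_-).
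\]
We will use two gauges, $\theta=0$ and $\theta=\vartheta$.

\section{Sound and Landau damping}\label{sec:sound}

Let $q\neq0$ and $\im z\ge0$. Call the ball $\mathcal B_k$ \emph{singular} if $\min(|k|,|k+q|)\le3$, and \emph{regular} otherwise. Let $m_k$ be the value of $m$ at $p=k$. The following infrared bound is proved in Appendix \ref{app:resp}.

\begin{lemma}\label{lem:resp}
Let $h\in C^2_c(\mathcal B_k)$. If $\mathcal B_k$ is regular, assume $\|h\|_{C^2}\le1$. If it is singular, assume $|h|\le(cc')^2$ and $\|h\|_{C^2}\le\la^{-C}$ for a fixed $C$. Then
\begin{equation}\label{local}
\Big|\int\frac{h\,\kappa_{ab}}{z-\Phi_{ab}}\,dp\Big|\ls\frac{\la^{-4/5}}{m_k}.
\end{equation}
The response operator
\[
\Pi T=\cU'\,\frac{\kappa\circ(\cU'T\cU)}{z-\Phi}\,\cU
\]
satisfies $|\Pi T|_-\ls\la^{-4/5}|T|_+$ for all potentials $T$. It is analytic in $\im z>0$ and strongly continuous up to the real axis.
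\end{lemma}

In the gauge $\theta=0$, with $Z^\flat=0$, equation \eqref{fiber} says that $Q=\Pi\Lambda_1[u,Q]$. By \eqref{basic} and the lemma, it is solved by a Neumann series with ratio $O(\la^{1/5})$. Insert the solution into \eqref{L1} and take real and imaginary parts. This gives an equation $\cM\,(r,\vartheta)^T=-(f^r,f^\vartheta)^T$, where $f^r,f^\vartheta$ are the transforms of $\re f,\im f$ together with the initial data, and
\begin{equation}\label{M}
\cM(z,q)=\begin{pmatrix}F_+(q)&-iz\\ iz&F_-(q)\end{pmatrix}+\Sigma(z,q),\qquad|\Sigma|\ls\frac{\la^{6/5}}{\jb q}.
\end{equation}
The \emph{dispersion function} is $\cD=-\det\cM$. Its zeros are the collective modes of the linearized HFB equations. Put
\[
\Omega(q)=|q|\sqrt{F_+(q)}=(1+O(\la))\sqrt{|q|^4+2\la\rho_0\hat w(q)q^2}.
\]

\begin{theorem}\label{thm:sound}
For all $q\ne0$ and $\im z\ge0$,
\begin{align}
|\cD(z,q)-(z^2-\Omega(q)^2)|&\ls\la^{1/5}\big(|z|^2+\Omega(q)^2\big),\label{gapless}\\
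|\cD(z,q)|&\gs_\la q^2/\jb q.\label{damped}
\end{align}
\end{theorem}

\begin{proof}
\emph{Step 1: short waves.} Let $\Omega_1=\min(\Omega,1)$. If $|q|\ge\la^{1/2}$, then $\Omega\asymp q^2$, and \eqref{M} and Lemma \ref{lem:sym}(i) give
\begin{equation}\label{short}
|\cD-(z^2-\Omega^2)|\ls\la^{1/5}\,\Omega_1\,(|z|+\Omega).
\end{equation}
This implies \eqref{gapless} for these $q$.

\emph{Step 2: long waves.} Let $|q|\le\la^{1/2}$. We use the gauge $\theta=\vartheta$, in which $u_\pm=r$, and we put
\[
\zeta=|z|+\la^{1/2}|q|,\qquad P=\la|r|+\zeta|\vartheta| .
\]
By \eqref{R},
\[
R=z(\cU'\cU-1)-(p'^2-p^2)(\cU'S\cU-S)+S(e'-e).
\]
The matrix $\cU'S\cU-S$ is $O(cc')$, and it is $O(\la/p^2)$ for $|p|\ge2\la^{1/2}$. Lemma \ref{lem:sym}(ii) therefore gives $|R|\ls\zeta cc'$ and $\|R\|_{C^2}\ls\la^{-C}\zeta$. Outside a fixed ball around the origin, the Schwartz seminorms of $R$ are $O(\la^{1/2}\zeta)$. So \eqref{local} applies to the terms containing $R$, and the resulting bounds are summable in $k$. By \eqref{ccn} and the embedding $L^1\subset H^{-4}$, also $|\cU'\kappa^d\cU|_-\ls\la^{-4/5}\zeta$. Thus \eqref{fiber} yields $|Q|_-\ls\la^{-4/5}(|\Lambda_1|_++\zeta|\vartheta|)$. With \eqref{basic} we conclude that
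\begin{equation}\label{QP}
|Q|_-\ls\la^{-4/5}P,\qquad|\Lambda_1|_+\ls P,\qquad|V_1(p',p)|\ls cc'P .
\end{equation}
The real part of \eqref{L1} now shows that the first component of $\cM(r,\vartheta)^T$ is
\begin{equation}\label{row1}
F_+r-iz\vartheta+O(\la^{1/5}P).
\end{equation}

For the second component we use the continuity equation. By \eqref{lincont}, this component equals $-(2\rho_0)^{-1}$ times
\begin{equation}\label{contfiber}
-iz\varrho_1+iq\cdot J_1=-2i\rho_0zr-2\rho q^2\vartheta-\frac i2\int\tr\Big(\big(z-S(p'^2-p^2)\big)Q\Big)dp .
\end{equation}
Here we used $Q_{--}(p',p)=Q_{++}(-p,-p')$. By \eqref{fiber} and \eqref{R}, the trace equals
\begin{multline*}
\tr\big((R^T+z-\Phi^d)(Z-i\vartheta\kappa^d)\big)\\
=\tr(R^TZ)+\tr(\kappa^dV_1)-i\vartheta\tr(R^T\kappa^d)+2i\vartheta(E'-E)(n-n').
\end{multline*}
The first three terms have integrals $O(\la^{-4/5}\zeta P)$, by \eqref{local}, \eqref{QP} and \eqref{ccn}. In the last term we use $E'-E=p'^2-p^2+O(\la^{1/2}|q|)$ and the sum rule
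\[
\int(p'^2-p^2)(n-n')\,dp=2q^2\int n\,dp=2q^2\big(\rho-\rho_0+O(\la^{1/2})\big).
\]
This cancels the thermal part of $2\rho q^2\vartheta$ in \eqref{contfiber}. The second component is therefore
\begin{equation}\label{row2}
izr+q^2\vartheta+O(\la^{-4/5}\zeta P).
\end{equation}
Take $(\la r,\zeta\vartheta)$ as unknowns and multiply \eqref{row2} by $\la/\zeta$. Then $\cM$ turns into the bounded matrix
\begin{equation}\label{scaled}
\begin{pmatrix}F_+/\la&-iz/\zeta\\ iz/\zeta&\la q^2/\zeta^2\end{pmatrix}+O(\la^{1/5}),
\end{equation}
whose determinant is $-\cD/\zeta^2$. Since $\zeta\asymp|z|+\Omega$, this proves \eqref{gapless}.

\emph{Step 3: the dissipation identity.} Let $\delta>0$ be a small number, independent of $\la$, to be fixed below. If $|z-\Omega|$ and $|z+\Omega|$ are both at least $\delta\Omega_1$, then Steps 1 and 2 give
\begin{equation}\label{outside}
\cD=(z^2-\Omega^2)\big(1+O(\la^{1/5}/\delta)\big),
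\end{equation}
and hence \eqref{damped}. Because $\cD(-\bar z,-q)=\overline{\cD(z,q)}$, it remains to treat the half-disc $|z-\Omega|\le\delta\Omega_1$.

By \eqref{M}, $\cM_{11}=F_+(1+O(\la^{1/5}))$ everywhere. Put $\cD_*=\cD/\cM_{11}$. Let $z=\omega$ lie on the real diameter of the half-disc. Choose $\xi=(r,\vartheta)$ with $\vartheta=1$ and
\begin{equation}\label{rr}
r=-\frac{\cM_{12}}{\cM_{11}}=\frac{i\omega}{F_+}\big(1+O(\la^{1/5})\big).
\end{equation}
Then $\langle\xi,\cM\xi\rangle=-\cD_*$, so $\im\cD_*=-\im\langle\xi,\Sigma\xi\rangle$.

Work in the gauge $\theta=0$ and use the pairing $\langle T,Q\rangle=\int\tr(T^*Q)\,dp$. The definitions of $\Lambda_1$ and $Y_\pm$ show that $\langle\Lambda_1[0,Q],Q\rangle$ is real and that
\[
\langle\Lambda_1[u,0],Q\rangle=2\rho_0\sum_a\overline{u_a}\,Y_a[Q]=4\rho_0\langle\xi,\Sigma\xi\rangle .
\]
Since $\langle\Lambda_1[u,Q],Q\rangle=\langle V_1,Z\rangle$, we obtain
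\begin{equation}\label{diss}
\im\cD_*(\omega)=\frac\pi{4\rho_0}\sum_{a,b}\int|(V_1)_{ab}|^2\,\kappa_{ab}\,\delta_0(\omega-\Phi_{ab})\,dp,
\end{equation}
where $\delta_0$ is the Dirac distribution. Every term is nonnegative, because $\omega>0$ and $\kappa_{ab}$ has the sign of $\Phi_{ab}$. By \eqref{gauge}, the right side may be evaluated in any gauge.

\emph{Step 4: the dissipation is strictly positive.} We keep only $a=b=+$. Write $p=p_\perp+p_\parallel q/|q|$, and restrict $p_\perp$ to a fixed annulus $\ell\le|p_\perp|\le2\ell$. For $|p_\parallel|\le1$ we have
\[
\Phi_{++}=2p_\parallel|q|+q^2+O(\la|q|)\quad\text{in }C^1 .
\]
Also $|\omega-q^2|\ls(\delta+\la^{1/2})|q|$. So the surface $\Phi_{++}=\omega$ contains a graph $\mathcal G$ over the annulus, on which $p_\parallel=O(\delta+\la^{1/2})$. We claim that on $\mathcal G$
\begin{equation}\label{vertex}
(V_1)_{++}=2\la\rho_0\,r\,\big(\hat w(q)+\hat w(p)+O(\delta+\la^{1/5})\big).
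\end{equation}

If $|q|\le\la^{1/2}$, use the gauge $\theta=\vartheta$. By \eqref{rr}, $P\asymp\la|r|$. On $\mathcal G$ we have $\Lambda_1[0,Q]=O(\la^{1/5}P)$, $\vartheta R=O(\la^{1/2}P)$ and $\cU,\cU'=1+O(\la)$. The main term is $\la\rho_0r(2\hat w(q)+\hat w(p)+\hat w(p'))$, and \eqref{vertex} follows.

If $|q|\ge\la^{1/2}$, use the gauge $\theta=0$. Now $|r|\asymp1$ and $|\Lambda_1[0,Q]|_+\ls\la^{6/5}\jb q^{-1/2}$. Since $m\asymp\jb q$ near $\mathcal G$, this gives $\Lambda_1[0,Q]=O(\la^{6/5})$ on $\mathcal G$. The main term is
\[
\Lambda_1[u,0]_{++}=2\la\rho_0r\big(\hat w(q)+\hat w(p)\big)+\la\rho_0(r-i)\big(\hat w(p')-\hat w(p)\big).
\]
By \eqref{rr},
\[
\frac{r-i}r=1-\frac{F_+}\omega+O(\la^{1/5})=O\Big(\delta+\la^{1/5}+\frac{\la^{1/2}}{|q|}\Big).
\]
As $\hat w(p')-\hat w(p)=O(\min(|q|,1))$, we again obtain \eqref{vertex}.

We use two annuli. The first has $\ell$ so small that $\hat w(p)\ge\frac34\hat w(0)$ for $|p|\le3\ell$. The second has $\ell$ so large that $|\hat w(p)|\le\frac14\hat w(0)$ for $|p|\ge\ell$. Take the first if $\hat w(q)\ge-\frac12\hat w(0)$, and the second otherwise. For $\delta$ and then $\la$ small, we have $|\hat w(q)+\hat w(p)|\ge\frac14\hat w(0)$ on $\mathcal G$, and hence
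\[
|(V_1)_{++}|\gs\la|r|\gs_\la\min(|q|,1).
\]
On $\mathcal G$ we also have $\kappa_{++}\gs\min(\omega,1)\gs_\la\min(|q|,1)$, and $\delta_0(\omega-\Phi_{++})$ gives $\mathcal G$ a mass $\gs1/|q|$. Thus \eqref{diss} yields
\begin{equation}\label{imD}
\im\cD_*(\omega)\gs_\la\min(q^2,1)/\jb q .
\end{equation}

\emph{Step 5: conclusion.} By \eqref{outside} on the arc and \eqref{imD} on the diameter, $\cD_*$ maps the boundary of the half-disc into the complement of the ray $-i[0,\infty)$. By the argument principle, $\cD_*$ has no zeros inside. The maximum principle for $1/\cD_*$ gives $|\cD_*|\gs_\la\min(q^2,1)/\jb q$ in the half-disc. Since $|\cM_{11}|\gs_\la\jb q^2$, this is \eqref{damped}.
\end{proof}

We record a consequence. Equation \eqref{M} gives $|\cD-(z^2-E(q)^2)|\ls\la^{6/5}(|z|+q^2)/|q|$ for $|q|\ge1$. Combining this and \eqref{gapless} with \eqref{damped}, we get
\begin{equation}\label{Dlower}
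|\cD|\gs_\la\begin{cases}|z|^2+q^2,&|q|\le1,\\ |z^2-E(q)^2|+|q|,&|q|\ge1.\end{cases}
\end{equation}

\section{Return to Equilibrium}\label{sec:return}

In this section and in Appendix \ref{app:disp}, $\la$ is fixed and all constants may depend on it. Recall that $s=6$.

\begin{theorem}\label{thm:main}
Assume (a)--(c). There is $\varepsilon_0>0$ with the following property. Let the initial data satisfy $\gamma(0)=\gamma(0)^*$, $\sigma(0)=\sigma(0)^T$ and
\[
\varepsilon:=\|\jb x(\phi(0)-\phi_\beta)\|_{H^s(\R^3)}+\|\jb x(\Gamma(0)-\Gamma_\beta)\|_{H^s(\R^6)}\le\varepsilon_0 .
\]
Then the following hold, with $\theta$ as in \eqref{ansatz}.
\begin{enumerate}
\item[(i)] \emph{Global existence and stability.} The HFB equations have a unique solution with $(\phi-\phi_\beta,\Gamma-\Gamma_\beta)\in C([0,\infty);H^s\times H^s)$. For all $t\geq0$,
\[
\|\phi-e^{i\theta}\phi_\beta\|_{H^s}+\|\Gamma-\Gamma_\beta^\theta\|_{H^s}+\|\nabla\theta\|_{L^2}+\|\theta\|_{L^\infty}\ls\varepsilon .
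\]
\item[(ii)] \emph{Nonlinear Landau damping.}
\[
\int_0^\infty\Big(\|\phi-e^{i\theta}\phi_\beta\|^2_{H^{s-1/2}}+\|\nabla_{t,x}\theta\|_{L^2}^2+\|\varrho-\rho\|_{L^2}^2+\|J\|^2_{L^2}\Big)dt\ls\varepsilon^2 .
\]
\item[(iii)] \emph{Scattering.} There is $Q_\infty\in H^s(\R^6)$ such that, as $t\to\infty$,
\[
\|\phi-e^{i\theta}\phi_\beta\|_{H^s}+\|\nabla\theta\|_{L^2}+\big\|\Gamma-\Gamma_\beta^\theta-e^{-itS\Lambda_\beta}Q_\infty e^{it\Lambda_\beta S}\big\|_{H^s}\to0 .
\]
\item[(iv)] \emph{Return to equilibrium.} As $t\to\infty$,
\[
\|\phi-\phi_\beta\|_{L^\infty(\R^3)}+\|\Gamma-\Gamma_\beta\|_{L^\infty(\R^6)}\to0 .
\]
\end{enumerate}
\end{theorem}

Equation \eqref{hfb2} preserves the condition $\Gamma\ge0$. If the data define a state, then (iv) and Wick's theorem show that all its correlation functions converge uniformly to those of the Gibbs state.

\paragraph{Space-time norms.}
All norms are taken over a time interval $[0,T]$, and no constant depends on $T$. Let $L^2_\pm$ be the space $L^2_t$ with values in $\|\cdot\|_\pm$, and let
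\[
\cY=L^\infty H^s\cap L^2H^{s-1/2}\cap L^4W^{s,3},\qquad\cF=L^2H^{s+1/2}+L^{4/3}W^{s,3/2}.
\]
For $j=1,2,3$ define the maximal function norm
\[
\|Z\|_{(j)}^2=\sum_{l\in\mathbb Z}\ \sup_{t}\ \sup_{x:\,l\le x_j\le l+1}\|Z(t,x,\cdot)\|_{L^2_y}^2 .
\]
The norm $\|Z\|_\cX$ is the sum of
\[
\|Z\|_{L^\infty H^s}+\|Z\|_{L^2_-}+\sum_{|\nu|\le s}\|\p^\nu_{x,y}Z\|_{L^4_tL^3_xL^2_y}+\sum_j\|M_x^{1/2}Z\|_{(j)}
\]
and the same expression for $Z^*$. The next proposition is proved in Appendix \ref{app:disp}.

\begin{proposition}\label{prop:disp}
For all potentials $V$ and kernels $Z_0$ and $Z$,
\begin{align}
\|e^{-it\cE}Z_0\|_\cX&\ls\|\jb xZ_0\|_{H^s},\label{d1}\\
\|\cI(SVN-NVS)\|_\cX&\ls\|V\|_{L^2_+},\label{d2}\\
\|\cI(SVZ)\|_\cX+\|\cI(ZVS)\|_\cX&\ls\|V\|_{L^2_+}\|Z\|_\cX.\label{d3}
\end{align}
If $T=\infty$ and the right sides are finite, then $e^{it\cE}$ applied to each of these terms converges in $H^s$ as $t\to\infty$. Moreover, solutions of
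\begin{equation}\label{dampedS}
i\p_tu=(-\Delta+e_\infty-iM^{-1})u+f
\end{equation}
satisfy $\|u\|_\cY\ls\|u(0)\|_{H^s}+\|f\|_\cF$.
\end{proposition}

We now turn Theorem \ref{thm:sound} into a decay estimate.

\begin{proposition}\label{prop:lin}
Let $(u,\theta,Z)\in C([0,T];H^s\times L^2\times H^s)$ solve \eqref{L1}--\eqref{L2}, with $\p_t\theta=\chi\im u$ and $\theta(0)=0$. Suppose that
\begin{equation}\label{contflat}
\p_t(\varrho_1+\varrho^\flat)+\operatorname{div}(J_1+J^\flat)=0
\end{equation}
for some $\varrho^\flat\in C([0,T];L^2)$ and $J^\flat\in L^2L^2$. Put $\varrho_{\rm in}=(\varrho_1+\varrho^\flat)(0)$. Then
\begin{multline*}
\|u\|_{L^2H^{s-1/2}}+\|\nabla\theta\|_{L^2L^2}+\|Z\|_{L^2_-}\ls\|u(0)\|_{H^s}+\|\jb x\varrho_{\rm in}\|_{L^2}+\|f\|_\cF\\
+\|Z^\flat\|_\cX+\|\varrho^\flat\|_{L^2L^2\cap L^\infty L^2}+\|J^\flat\|_{L^2L^2}.
\end{multline*}
\end{proposition}

\begin{proof}
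Extend $f,Z^\flat,\varrho^\flat,J^\flat$ by zero for $t>T$. At time $T$, add to $u$ the real function
\[
(2\rho_0)^{-1}\chi\big(d(\cU Z^\flat\cU)+\varrho^\flat\big)(T),
\]
and continue by solving the linear system. This jump keeps $\chi(\varrho_1+\varrho^\flat)$ continuous at $T$. By \eqref{lincont}, equation \eqref{contflat} then holds on $(0,\infty)$ at wave numbers $|q|\le1$. The linear system is a bounded perturbation of a unitary flow, so the Laplace transforms exist for large $\im z$. Since $\cD\ne0$, the fiber equations continue them analytically to $\im z>0$.

Let $u^\flat$ solve \eqref{dampedS} with the same source $f$, the same initial value and the same jump as $u$. Put
\[
\mathfrak e=\jb q^{-1/2}(|u^\flat_+|+|u^\flat_-|)+|Z^\flat|_-+1_{|q|\le1}\Big(|\varrho^\flat|+|J^\flat|+\frac{|\hat\varrho_{\rm in}(q)|}{|z|+|q|}\Big).
\]
By Proposition \ref{prop:disp}, Plancherel's theorem and Hardy's inequality, the norm of $\jb q^s\mathfrak e$ in $L^2(d\re z\,dq)$ is bounded by the right side of the claim, uniformly in $\im z>0$. By the Paley-Wiener theorem it suffices to prove
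\begin{equation}\label{goal}
\jb q^{-1/2}(|u_+|+|u_-|)+|q||\theta|+|Z|_-\ls\mathfrak e .
\end{equation}
Let $\Delta_\pm=|z\mp E(q)|+\jb q^{-1}$. By \eqref{dampedS}, the total source in the equation for $u_\pm$, including the data and the jump, is $O(\Delta_\pm|u^\flat_\pm|)$. The actual gauge is $\theta=0$ for $|q|>1$ and $\theta=\vartheta/(1-iz)$ for $|q|\le1$.

\emph{Case 1: $|q|\ge\la^{1/2}$ or $|z|\ge1$.} We use the gauge $\theta=0$. Eliminating $Q$ adds a source $O(\jb q^{-1/2}|Z^\flat|_-)$, so the source for $u_\pm$ is $O(\Delta_\pm\jb q^{1/2}\mathfrak e)$. In the coordinates $u_\pm$ we have $\cM=\diag(E-z,E+z)+O(\jb q^{-1})$. By \eqref{Dlower}, $|\det\cM|\gs\Delta_+\Delta_-$. Cramer's rule gives $|u_\pm|\ls\jb q^{1/2}\mathfrak e$, and then the Neumann series gives $|Z|_-\ls\mathfrak e$. For $|q|\le1$ we return to the actual gauge by \eqref{gauge}, with $|\tau|\le|\vartheta|\ls\mathfrak e$. This proves \eqref{goal}.

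\emph{Case 2: $|q|\le\la^{1/2}$ and $|z|\le1$.} We use the gauge $\theta=\vartheta$ and repeat Step 2 of the proof of Theorem \ref{thm:sound}. The term $Z^\flat$ adds $O(\mathfrak e)$ to $|Q|_-$, to $|\Lambda_1|_+$ and to \eqref{row1}. It adds $O(\zeta\mathfrak e)$ to \eqref{contfiber}, because $|z|+|p'^2-p^2|\ls\zeta\jb p$. The source in the real part of \eqref{L1} is $O(\mathfrak e)$. By \eqref{contflat}, the left side of \eqref{contfiber} is $O(\zeta\mathfrak e)$. So the matrix \eqref{scaled} maps $(\la r,\zeta\vartheta)$ to a vector of size $O(\mathfrak e)$. Its inverse is bounded, by \eqref{Dlower}. Hence $|r|+\zeta|\vartheta|+|Z|_-\ls\mathfrak e$. We return to the actual gauge with $\tau=iz\vartheta/(1-iz)$, which satisfies $|\tau|\le\zeta|\vartheta|$. This proves \eqref{goal} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i), (ii) {[Global Bounds]}]
\emph{Local theory.} In the unknowns $(\phi-\phi_\beta,\Gamma-\Gamma_\beta)$, the HFB equations consist of the unitary flow generated by the Laplacians and a continuous polynomial map of $H^s(\R^3)\times H^s(\R^6)$. Indeed, $\Lambda-\Lambda_\beta$ is the sum of a kernel in $H^s$ and the scalar function $v*(\varrho-\rho)\in H^\infty$. The latter commutes with $\Gamma_{\rm vac}$, the multiplier $\Gamma_\beta-\Gamma_{\rm vac}$ is Schwartz, and kernels in $H^s$ form an algebra under composition. So there is a unique maximal solution, and it exists as long as its norm stays finite. Define $(u,\theta,Z)$ by \eqref{ansatz} and put
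\[
\mathfrak a(T)=\|u\|_\cY+\|\nabla\theta\|_{L^2L^2}+\|Z\|_\cX .
\]
On compact time intervals, the terms other than $\cE Z$ and $-\Delta u$ on the right of \eqref{Zeq} and \eqref{ueq} are bounded in $H^s$. The homogeneous estimates of Appendix \ref{app:disp} and Minkowski's inequality show that $\mathfrak a$ is finite and continuous. (For $|q|\le1$, the $L^2_-$ norm on a finite interval is controlled by the $L^\infty H^s$ norm.) Also $\mathfrak a(0)\ls\varepsilon$. We will prove that
\begin{equation}\label{boot}
\mathfrak a\ls\varepsilon+\mathfrak a^2\qquad\text{whenever }\mathfrak a\le1 .
\end{equation}

\emph{The nonlinear remainders.} Since $\p_t\theta=\chi\im u$, we have $\|\p_t\theta\|_{L^2L^2\cap L^\infty L^2}\ls\mathfrak a$ and
\[
\|\nabla\theta(t)\|_{L^2}^2\le2\|\nabla\theta\|_{L^2L^2}\|\nabla\p_t\theta\|_{L^2L^2}\ls\mathfrak a^2 .
\]
By the Sobolev and Bernstein inequalities, $\theta$ and each of its spatial derivatives is $O(\mathfrak a)$ in $L^\infty_{t,x}$. This has two consequences.
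\begin{itemize}
\item The maps $K\mapsto K^{\pm\theta}-K$ and $u\mapsto(e^{\pm i\theta}-1)u$ have norm $O(\mathfrak a)$ in $\|\cdot\|_\pm$ and in all the Sobolev spaces used here.
\item The kernels $N^{\pm\theta}-N$, $e(D)^\theta-e(D)$ and $\cU X\cU-X$ are smooth and decay rapidly in $x-y$. They involve $\theta$ only through $\nabla_{t,x}\theta$ and $\theta(x)-\theta(y)$, and $\|\theta-\theta(\cdot-\ell)\|_{L^2}\le|\ell|\|\nabla\theta\|_{L^2}$. So they are $O(\mathfrak a)$ in $L^2_+\cap L^2_-\cap L^\infty H^s$, and they differ from their linear parts by $O(\mathfrak a^2)$.
\end{itemize}
We apply these facts to \eqref{Qg} and \eqref{V}, together with \eqref{basic} and the bound $\|v\sharp|\vec u\rangle\langle\vec u|\|_+\ls\|u\|_{H^s}\|u\|_{L^2}$. This gives
\begin{gather}
\|Q\|_{L^2_-}+\|V_1\|_{L^2_+}\ls\|u\|_{L^2H^{s-1/2}}+\|\nabla\theta\|_{L^2L^2}+\|Z\|_{L^2_-},\label{V1}\\
\|Q^g-Q\|_{L^2_-\cap L^\infty H^s}+\|V-V_1\|_{L^2_+}\ls\mathfrak a^2.\notag
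\end{gather}
By \eqref{Zeq}, equation \eqref{L2} holds with
\[
Z^\flat=e^{-it\cE}Z(0)+\cI\big(S(V-V_1)N-N(V-V_1)S\big)+\cI(SVZ-ZVS).
\]
Proposition \ref{prop:disp} gives $\|Z^\flat\|_\cX\ls\varepsilon+\mathfrak a^2$.

By \eqref{ueq}, equation \eqref{L1} holds with $\|f\|_\cF\ls\mathfrak a^2$. To see this, note that $A-p^2-e_\infty$ and $B$ are smoothing, and that $Y_+$ maps $\|\cdot\|_-$ to $H^{s+1/2}$. Hence all terms of $f$ that do not come from $\mathcal N$ are $O(\mathfrak a^2)$ in $L^2H^{s+1/2}$, and so is $v*|u^g|^2$. For the other terms of $\mathcal N$ we use $\jb{p'}\le m\jb p$ and H\"older's inequality:
\begin{align*}
\|(v\sharp Q^g_{+b})u^g_b\|_{L^2H^{s+1/2}}&\ls\|Q^g\|_{L^2_-}\|u\|_{L^\infty H^{1/2}},\\
\|(v*(\varrho-\rho))u^g\|_{L^{4/3}W^{s,3/2}}&\ls\|\varrho-\rho\|_{L^2L^2}\|u\|_{L^4W^{s,3}} .
\end{align*}
The density and the current are
\begin{align*}
\varrho-\rho&=2\rho_0\re u^g+\rho_0|u^g|^2+d(Q^g),\\
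J&=2\varrho\nabla\theta+2\rho_0\im\big((1+\bar u^g)\nabla u^g\big)+j(Q^g).
\end{align*}
Both are $O(\mathfrak a)$ in $L^2L^2$. The differences $\varrho^\flat=\varrho-\rho-\varrho_1$ and $J^\flat=J-J_1$ are $O(\mathfrak a^2)$ in $L^2L^2\cap L^\infty L^2$. For this choice \eqref{contflat} is the exact conservation law \eqref{cont}, and $\|\jb x\varrho_{\rm in}\|_{L^2}\ls\varepsilon$.

\emph{Closing the estimate.} Proposition \ref{prop:lin} now shows that the right side of \eqref{V1} is $\ls\varepsilon+\mathfrak a^2$. Then \eqref{L2} and \eqref{d2} give $\|Z\|_\cX\ls\varepsilon+\mathfrak a^2$. Finally, $u$ solves \eqref{dampedS} with the source
\begin{equation}\label{usource}
f+iM^{-1}u+(A-p^2-e_\infty)u+B\bar u+\p_t\theta-i\Delta\theta+Y_+[Q].
\end{equation}
Its $\cF$-norm is $\ls\varepsilon+\mathfrak a^2$, so $\|u\|_\cY\ls\varepsilon+\mathfrak a^2$. This proves \eqref{boot}.

By continuity, $\mathfrak a\ls\varepsilon$ on the whole interval of existence. Since $\|\theta(t)\|_{L^2}\ls\varepsilon t^{1/2}$, the norm of the solution cannot blow up in finite time. Statements (i) and (ii) follow, because
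\begin{equation}\label{back}
\phi-e^{i\theta}\phi_\beta=\sqrt{\rho_0}\,u,\qquad\Gamma-\Gamma_\beta^\theta=\cU^\theta(Z+N-N^\theta)\,\cU^\theta .
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii), (iv) {[Convergence]}]
The semigroup of \eqref{dampedS} tends strongly to zero in $H^s$. The $\cF$-norm of \eqref{usource} on $[T,\infty)$ tends to zero as $T\to\infty$. Hence $\|u(t)\|_{H^s}\to0$. Since $\nabla\theta$ and $\nabla\p_t\theta$ lie in $L^2L^2$, we have $\|\nabla\theta(t)\|_{L^2}\to0$. So $\theta$ and its spatial derivatives tend to zero uniformly. It follows that $N-N^\theta\to0$ in $H^s(\R^6)$, and that $\cU^\theta\to\cU$ in the operator norm of $H^s$.

By \eqref{Zeq} and Proposition \ref{prop:disp}, $e^{it\cE}Z(t)$ has a limit $Z_\infty$ in $H^s$. Now \eqref{back} gives (iii) with $Q_\infty=\cU Z_\infty\cU$.

Because $H^s(\R^6)\subset L^\infty$, the dispersive estimate \eqref{disp} and a density argument show that $e^{-it\cE}Z_\infty\to0$ in $L^\infty$. Also $\Gamma_\beta^\theta-\Gamma_\beta\to0$ in $L^\infty$. This proves (iv).
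\end{proof}

\appendix

\section{The infrared bound on the response}\label{app:resp}

\begin{lemma}\label{lem:osc}
Let $\varphi$ be a real smooth function on a closed unit ball, with derivatives of orders two and three bounded by $K\ge1$. Suppose that $|\nabla\varphi|\ge1/K$ throughout the ball, or that $\operatorname{Hess}\varphi\ge1/K$ throughout the ball. Then for $h\in C^2$ supported in the ball,
\[
\Big|\int he^{-it\varphi}dp\Big|\le CK^C\|h\|_{C^2}\jb t^{-3/2}.
\]
\end{lemma}

\begin{proof}
In the first case integrate by parts twice. In the second, let $p_*$ minimize $|\nabla\varphi|$, so that $|\nabla\varphi(p)|\ge|p-p_*|/(2K)$. Cut out the region $|p-p_*|\ls|t|^{-1/2}$ smoothly. On the rest, two integrations by parts give an integrand bounded by $CK^C\|h\|_{C^2}t^{-2}|p-p_*|^{-4}$.
\end{proof}

Put $\nu_k=|q|$ if $a=b$, and $\nu_k=\jb{2k+q}$ if $a\ne b$. By Lemma \ref{lem:sym}(iii), $|\nabla\Phi_{aa}|\gs\la^{1/2}|q|$ and $|\nabla\Phi_{a,-a}|\gs\la^{1/2}|p+p'|$, and $a\Phi_{a,-a}$ has Hessian $\gs\la^{1/2}$. On regular balls $E-p^2$ is $O(\la)$ with all derivatives, so these bounds hold without the factor $\la^{1/2}$. Lemma \ref{lem:osc}, applied to $a\Phi_{ab}/\nu_k$, gives
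\begin{equation}\label{osc}
\Big|\int he^{-it\Phi_{ab}}dp\Big|\le C_k\|h\|_{C^2}\jb{\nu_kt}^{-3/2},\qquad h\in C_c^2(\mathcal B_k).
\end{equation}
Here $C_k=O(1)$ on regular balls and $C_k=O(\la^{-C})$ on singular ones. With constants of the same kind,
\begin{equation}\label{kappa}
\|\kappa_{ab}\|_{C^4(\mathcal B_k)}\le C_k\min(\nu_k,1),\qquad m_k\ls\jb{\nu_k}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:resp}]
Write $(z-\Phi)^{-1}=-i\int_0^\infty e^{it(z-\Phi)}dt$. Then \eqref{osc} and \eqref{kappa} give \eqref{local} on regular balls. They also give analyticity, and continuity up to the real axis, on every ball.

Let $\mathcal B_k$ be singular. We claim that the image under $\Phi_{ab}$ of the measure $(cc')^2|\kappa_{ab}|\,dp$ on $\mathcal B_k$ has a density bounded by
\begin{equation}\label{dens}
C\la^{-3/4}\log(1/\la)\,\jb q^{-1}.
\end{equation}
In bipolar coordinates, $dp$ is a constant times $|q|^{-1}d(p^2)\,d(p'^2)$ times the angular measure. By Lemma \ref{lem:sym}(i), the image of $(cc')^2dp$ under $p\mapsto(E,E')$ is therefore at most $C|q|^{-1}dE\,dE'$. By symmetry we may assume $E\le E'$. Then $\la^{5/4}\ls E\ls1$ and $|\kappa_{ab}|\ls1/E$. The density at $\omega$ is at most
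\[
C|q|^{-1}\int|\kappa_{ab}|\,dE,
\]
where the integral runs over the admissible part of the line $E'-abE=|\omega|$. This gives \eqref{dens} if $|q|\ge\la^{3/4}$.

If $|q|\le\la^{3/4}$, then $|\nabla E|\ls\la^{1/2}+|p|$ and $|p|\ls E^{1/2}$ imply
\[
E'-E\ls|q|(\la^{1/2}+E^{1/2})\ls|q|\la^{-3/4}E\ls E .
\]
For $a=b$ this gives $|\kappa_{ab}|\ls(E'-E)/E^2\ls|q|\la^{-3/4}/E$, and \eqref{dens} follows. For $a\ne b$ it shows that $E\asymp|\omega|$ and that $E$ lies in an interval of length $\ls|q|\la^{-3/4}|\omega|$. Again \eqref{dens} follows.

Now let $\eta=\nu_k\la^{L}$ with $L$ large. The range of $\Phi_{ab}$ on $\mathcal B_k$ has length $O(\la^{-C}\nu_k)$. So \eqref{dens} gives
\[
\Big|\int\frac{h\,\kappa_{ab}}{z+i\eta-\Phi_{ab}}\,dp\Big|\ls\frac{\la^{-3/4}\log^2(1/\la)}{\jb q}\ls\frac{\la^{-4/5}}{m_k}.
\]
By \eqref{osc} and \eqref{kappa}, replacing $z+i\eta$ by $z$ changes the integral by at most
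\[
\la^{-C}\min(\nu_k,1)\int_0^\infty(1-e^{-\eta t})\jb{\nu_kt}^{-3/2}dt\ls\frac{\la^{L/2-C}}{m_k}.
\]
This proves \eqref{local}.

Since $H^4(\R^3)\subset C^2$, duality and \eqref{local} give $|\chi_k\Pi K|_-\ls\la^{-4/5}|\chi_kK|_+$ for kernels $K$. We square and sum over $k$. For a multiplication operator the fiber is constant, but the sum over regular balls still converges. Indeed, $\kappa_{aa}$ and $(\cU'\cU)_{a,-a}$ decay rapidly in $\min(|p|,|p'|)$, uniformly in $\la$, with an additional factor $\min(|q|,1)$ for $\kappa_{aa}$. Strong continuity follows by dominated convergence in $k$.
\end{proof}

\section{Dispersive estimates}\label{app:disp}

We prove Proposition \ref{prop:disp}. All arguments apply to each matrix entry separately, and also with $x$ and $y$ exchanged.

\paragraph{The free flow.}
Let $G_t$ be the convolution kernel of $M^{-5}e^{-itE}$. Then
\begin{equation}\label{disp}
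\|e^{-itE}\|_{L^1\to L^\infty}\ls|t|^{-3/2},\qquad|G_t(x)|\ls(1+|t|+|x|)^{-3/2}.
\end{equation}
For $|t|\le1$ the first bound follows from the one for $e^{it\Delta}$, because $e^{-it(E-p^2)}$ is convolution with a bounded measure. For $|t|\ge1$ decompose with the $\chi_k^2$. Each piece is $O(|t|^{-3/2})$ by Lemma \ref{lem:osc}. Away from the stationary point $p_*$ it is $O((|t||k-p_*|)^{-4})$, by four integrations by parts. For the second bound, note that the $k$-th piece is also $O(\jb x^{-3/2})$ when $|x|\ge C\jb k|t|$. So it is always $O(\jb k^{3/2}(1+|t|+|x|)^{-3/2})$, which is summable against $\jb k^{-5}$.

The sequence $\sup\{|G_t(x)|:t\in\R,\ |x_j-l|\le1\}$, $l\in\mathbb Z$, is summable. The $TT^*$ argument and \eqref{disp} thus give
\begin{equation}\label{hom1}
\|e^{-it\cE}Z_0\|_{L^4_tL^3_xL^2_y}\ls\|Z_0\|_{L^2},\qquad\|M_x^{1/2}e^{-it\cE}Z_0\|_{(j)}\ls\|Z_0\|_{H^3}.
\end{equation}
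By \eqref{osc}, multiplication by $e^{-it\Phi_{ab}}$, localized to $\mathcal B_k$, maps $H^4$ to $H^{-4}$ with norm $\ls\jb{\nu_kt}^{-3/2}$. Young's inequality and $TT^*$ give, in each fiber,
\begin{equation}\label{hom2}
\|\chi_k\cI F\|_{L^2H^{-4}}\ls\nu_k^{-1}\|\chi_kF\|_{L^2H^4},\qquad
\|\chi_ke^{-it\cE}Z_0\|_{L^2H^{-4}}\ls\nu_k^{-1/2}\|\chi_kZ_0\|_{L^2}.
\end{equation}
We have $m_k/\nu_k\ls1+|q|^{-1}$. Hence \eqref{hom1}, \eqref{hom2} and Hardy's inequality in $p'$ prove \eqref{d1}.

\paragraph{A transfer principle.}
We use the Christ-Kiselev argument \cite{CK} in the following form, which follows from the embedding $V^{\mathsf a}_{-,rc}\subset U^{\mathsf b}$ for $\mathsf a<\mathsf b$ \cite[Corollary 2.6]{HHK}. Suppose that $\|\int_Ie^{it\cE}F\,dt\|^{\mathsf a}\le\varpi(I)$ for all intervals $I$, where $\varpi$ is continuous and superadditive. Suppose that a space-time seminorm is bounded on free solutions with data of norm one, and that its $\mathsf b$-th power is subadditive over disjoint time intervals. If $\mathsf a<\mathsf b$, then this seminorm of $\cI F$ is $\ls\varpi([0,T])^{1/\mathsf a}$.

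We may take $\mathsf b=4$ for $L^\infty_tL^2$ and $L^4_tL^3_xL^2_y$, and $\mathsf b=2$ for $L^2_-$ and $\|\cdot\|_{(j)}$. If $\varpi([0,\infty))$ is finite, then $e^{it\cE}\cI F$ converges. This will give the convergence claim of Proposition \ref{prop:disp}.

\begin{proof}[Proof of \eqref{d2}]
Here $F=\kappa\circ V$. By \eqref{kappa} and the decay of $\kappa_{aa}$,
\[
\sum_k(1+m_k/\nu_k)^2\,|\chi_kF|_+^2\ls|V|_+^2 .
\]
The first bound in \eqref{hom2} gives the $L^2_-$ estimate. The dual of the second gives $\|\int_Ie^{it\cE}F\,dt\|_{H^s}\ls\|1_IV\|_{L^2_+}$. The transfer principle with $\mathsf a=2$ gives the $L^\infty H^s$ and $L^4$ estimates.

For the maximal function put $g(t,x)=\|\jb{x-y}^2M_x^{11/2}F(t,x,y)\|_{L^2_y}$. Since $s=6$ and $m\ls\jb{(p',p)}$, we have $\|g\|_{L^2_{t,x}}\ls\|V\|_{L^2_+}$. The flow in $y$ is unitary. Minkowski's inequality in the relative coordinate of $F$ therefore gives
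\[
\|M_x^{1/2}\cI F(t,x,\cdot)\|_{L^2}\ls\int\|G_{\pm(t-t')}(x-\cdot)\,g(t',\cdot)\|_{L^2}\,dt'.
\]
Apply the Cauchy-Schwarz inequality with the weight $\jb{t-t'}^{3/2}$, and use \eqref{disp}. The square of the right side is then
\[
\ls\iint\jb{x_j-x_j'}^{-3/2}g(t',x')^2\,dx'dt' .
\]
We take the supremum over each slab $l\le x_j\le l+1$ and sum over $l$.
\end{proof}

For \eqref{d3} we need a local smoothing estimate. Let $1=P_0+\sum_{j,\pm}P_{j,\pm}$ be a partition of unity by symbols of order zero in $D_x$. Here $P_0$ has compact support, and $P_{j,\pm}$ is supported where $\pm p_j'\ge\max(R_0,|p'|/4)$, with $R_0$ large.

\begin{lemma}\label{lem:smooth}
Let $i\p_tW=\cE W+g$ and $\varpi_l=\jb{x_j-l}^{-1}$. Uniformly in $l$,
\[
\|\varpi_lM_x^{1/2}P_{j,\pm}W\|_{L^2_{t,x,y}}^2\ls\|W\|_{L^\infty L^2}^2+\|\jb{x-y}^{-4}m^{1/2}W\|_{L^2}\,\|\jb{x-y}^4m^{-1/2}g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
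Let $\psi=P_{j,\pm}W$ and $\Theta=\arctan(x_j-l)$. Then
\[
i[E(D_x),\Theta]=\varpi_l^2D_j+D_j\varpi_l^2+i[e(D_x),\Theta].
\]
Let $\varsigma$ be a real symbol of order $1/2$ that equals $|p_j'|^{1/2}$ on the support of $P_{j,\pm}$. Then $\pm D_j\psi=\varsigma^2\psi$. The commutators $[\varsigma,\varpi_l^2]$ and $[e(D_x),\Theta]$ are bounded from $L^2(\varpi_l^2dx)$ to $L^2(\varpi_l^{-2}dx)$. Hence
\[
\pm\langle\psi,i[E(D_x),\Theta]\psi\rangle\ge\|\varpi_l\varsigma\psi\|^2-C\|\varpi_l\psi\|^2 .
\]
By the frequency support of $\psi$, we have $\|\varpi_l\psi\|\ls R_0^{-1/2}\|\varpi_l\varsigma\psi\|$ and $\|\varpi_lM^{1/2}\psi\|\ls\|\varpi_l\varsigma\psi\|$. For large $R_0$ the right side above is thus $\gs\|\varpi_lM^{1/2}\psi\|^2$. Now integrate $\p_t\langle\psi,\Theta\psi\rangle$ in time. The operator $E(D_y)$ commutes with $\Theta$. The source term is bounded as claimed, because $P_{j,\pm}\Theta P_{j,\pm}$ is bounded in the weighted norms, uniformly in $l$.
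\end{proof}

\begin{proof}[Proof of \eqref{d3}]
By taking adjoints it suffices to treat $F=VZ$, where $V=V_0+K$. Normalize $\|V\|_{L^2_+}=\|Z\|_\cX=1$. With $K_\ell(x)=K(x,x-\ell)$,
\begin{equation}\label{slices}
(KZ)(x,\cdot)=\int K_\ell(x)\,Z(x-\ell,\cdot)\,d\ell,\qquad\int\|K_\ell\|_{L^2H^{s-1/2}}\,d\ell\ls1 .
\end{equation}
Let $\chi_*(q)$ be smooth, equal to $1$ for $|q|\le1$ and equal to $0$ for $|q|\ge2$.

\emph{Step 1: the $L^2_-$ norm of $\chi_*\cI F$.} We claim that
\[
\|\jb{x-y}^{-4}\chi_*e^{-it\cE}F_0\|_{L^2}\ls\jb t^{-3/2}\|F_0\|_{L^1_xL^2_y}.
\]
By Minkowski's inequality we may take $F_0=\delta_{x'}\otimes f$. After localizing $p$ to $\mathcal B_k$, we may localize $p'$ to a fixed larger ball around $k$. The resulting kernel is a product. Its factor in $x$ is $O(\jb t^{-3/2})$ in $L^\infty$, by Lemma \ref{lem:osc}. Its factor in $y$ has the same $L^2$ norm as the $k$-th piece of $f$. Summing the squares over $k$ proves the claim.

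For $|q|\le2$ the weight $m^{1/2}\jb{(p',p)}^s$ is comparable to $\jb p^s$. By \eqref{slices}, $\|VZM^s\|_{L^2_tL^1_xL^2_y}\ls1$. Young's inequality in $t$ gives $\|\chi_*\cI F\|_{L^2_-}\ls1$.

\emph{Step 2: terms without loss of derivatives.} For $|\nu|\le s$, the kernel $\p_{x,y}^\nu F$ is a sum of terms $(\operatorname{ad}_\p^{\nu_1}V)\,\p_{x,y}^{\nu_2}Z$ with $|\nu_1|+|\nu_2|=|\nu|$. The commutator $\operatorname{ad}_\p$ differentiates $V_0$ and $K_\ell$. By \eqref{slices} and $H^{1/2}\subset L^3$, all these terms are $O(1)$ in $L^{4/3}_tL^{3/2}_xL^2_y$, except
\[
F_1=(\operatorname{ad}_\p^{\nu_1}K)Z,\qquad|\nu_1|=s .
\]
To the other terms we apply the dual of the first bound in \eqref{hom1} and the transfer principle with $\mathsf a=4/3$. This bounds their contributions to the $L^\infty H^s$ norm, to the $L^4$ norms, and to the $L^2_-$ norm of $(1-\chi_*)\cI F$. For the last of these we use \eqref{hom2} and the bound $m_k\ls\nu_k$ for $|q|\ge1$. By \eqref{hom1} the maximal function norms require only $|\nu|\le3$, so they are now bounded completely.

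\emph{Step 3: the exceptional term.} Since $m\ls\jb p\jb{p'}$, we can write $\operatorname{ad}_\p^{\nu_1}K=M^{1/2}\tilde KM^{1/2}$ with $\|\jb{x-y}^4\tilde K\|_{L^2_{t,x,y}}\ls1$. So $F_1=M_x^{1/2}F_2$, where $F_2=\tilde KM^{1/2}Z$. The representation in \eqref{slices} and H\"older's inequality give
\[
\|F_2\|_{L^{4/3}_tL^{6/5}_xL^2_y}\ls1,\qquad
\sum_l\|1_{l\le x_j\le l+1}F_2\|_{L^2_{t,x,y}}\ls\|M_x^{1/2}Z\|_{(j)}\ls1 .
\]
By the first bound and Young's inequality, $P_0F_1$ is covered by Step 2.

Consider $P_{j,\pm}F_1$. The square of the second norm is superadditive in time, by Minkowski's inequality. Lemma \ref{lem:smooth} with $g=0$, duality, and the transfer principle with $\mathsf a=2$ bound $\cI P_{j,\pm}F_1$ in $L^\infty L^2$ and in the $L^4$ norms.

For the local decay norm, pair $\cI P_{j,\pm}F_1$ with $g=(1-\chi_*)m^{1/2}\jb{x-y}^{-4}g_0$, where $\|g_0\|_{L^2_{t,x,y}}=1$. Let $W$ solve $i\p_tW=\cE W+g$ with $W(T)=0$. The pairing has modulus $|\int\langle M_x^{1/2}P_{j,\pm}W,F_2\rangle\,dt|$. By \eqref{hom2} and its dual, the right side in Lemma \ref{lem:smooth} is $O(1)$. So $M_x^{1/2}P_{j,\pm}W$ is $O(1)$ in $L^2$ on every slab, and the pairing is $O(1)$.
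\end{proof}

\begin{proof}[Proof of the estimate for \eqref{dampedS}]
The equation commutes with $M^s$, so we may take $s=0$. The multipliers $e^{-tM^{-1}}$, $t\ge0$, satisfy Mikhlin's condition uniformly. The semigroup therefore maps $L^{3/2}$ to $L^3$ with norm $\ls t^{-1/2}$. By the Hardy-Littlewood-Sobolev inequality, its Duhamel operator maps $L^{4/3}L^{3/2}$ to $L^4L^3$. We also have the energy inequality
\[
\|u(t)\|_{L^2}^2+2\int_0^t\|u\|_{H^{-1/2}}^2\,dt'\le\|u(0)\|_{L^2}^2+2\int_0^t|\langle u,f\rangle|\,dt' .
\]
It gives the bound in $L^\infty L^2\cap L^2H^{-1/2}$ for each of the three inputs separately: the data, $f\in L^2H^{1/2}$, and $f\in L^{4/3}L^{3/2}$. The $L^4L^3$ bound for the first two inputs is dual to the bound just obtained for the third, applied to the adjoint equation.
\end{proof}

\end{document}
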